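\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{exam}[equation]{Example}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\OO}{\mathscr O}
\newcommand{\EE}{\mathfrak E}
\newcommand{\bir}{\dashrightarrow}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dlog}{dlog}

\title{Bounding non-rationality of bases of rationally connected fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

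\begin{abstract}
We prove that if a variety has degree of irrationality at most $k$, then the base $C$ of any of its rationally connected fibrations has degree of irrationality bounded in terms of $k$ and $\dim C$. In particular, in fixed dimension the degree of irrationality is bounded in terms of the stable degree of irrationality. As an application we answer a question of Birkar and Loginov, in its strong form about MRC quotients, for Fano type log Calabi-Yau fibrations of any dimension over bases of dimension at most three.
\end{abstract}

\section{Introduction}

All fields have characteristic $0$, and in the first two sections the ground field is algebraically closed. A smooth Fano variety is rationally connected, but a component $D$ of one of its degenerations need not be. The failure is recorded by the maximal rationally connected (MRC) quotient $D\bir C$. One measure of the complexity of $C$ is its \emph{degree of irrationality} $\irr(C)$, the least degree of a dominant rational map $C\bir\PP^{\dim C}$.

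Birkar and Loginov \cite{BL} studied this on $3$-folds. Let $(X,B)\to Z$ be a Fano type log Calabi-Yau fibration with $\dim X=3$ and $\dim Z\ge1$, and let $D$ be a component of $B$ of coefficient $\ge t$ lying over a point. They showed that $C$ is a point or a curve of gonality bounded in terms of $t$. They asked whether, in every dimension, $D$ has a rationally connected fibration over a variety of bounded degree of irrationality \cite[Question 1.4]{BL}.

The question has a weak and a strong form. If any base is allowed, it amounts to bounding $\irr(D)$ (see Lemma \ref{l-rc}). Birkar and Qu \cite{BQ} proved this for irreducible fibres of generically $\epsilon$-lc Fano fibrations over curves. The strong form concerns the MRC quotient itself. The two agree when $C$ is a curve, since a curve dominated by $D$ has gonality at most $\irr(D)$. That argument is special to curves.

Our first result establishes the strong form for a class of fibrations which includes all projective pairs and all degenerations over curves.

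\begin{thm}\label{t-lcy}
Fix $d\in\mathbb N$ and $t>0$. Let $(X,B)\to Z$ be a Fano type log Calabi-Yau fibration with $\dim X=d$ and $\dim Z\le3$. Let $D$ be a component of $B$ of coefficient $\ge t$ which maps to a point of $Z$. Then the MRC quotient of $D$ has degree of irrationality bounded in terms of $d,t$.
\end{thm}

By \cite[Theorem 1.1]{B23}, this applies to every component of every fibre of an $\epsilon$-lc Fano fibration over a curve, with a bound depending on $d,\epsilon$.

The main ingredient, and our main result, is a general property of the degree of irrationality.

\begin{thm}\label{t-main}
Fix $k,e\in\mathbb N$. Let $D\bir C$ be a dominant rational map with rationally connected general fibres, where $\dim C=e$. Suppose that $D$ has a dominant rational map of degree $\le k$ onto a rationally connected variety; for instance, suppose $\irr(D)\le k$. Then $\irr(C)$ is bounded in terms of $k,e$.
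\end{thm}

The bound does not depend on $\dim D$, and the theorem holds over any field of characteristic $0$. It makes the two forms of the question equivalent for every $Z$.

The \emph{stable degree of irrationality} of $C$ is the minimum of $\irr(C\times\PP^m)$ over all $m\ge0$; see \cite{Ba,BPELU,CM} for this and related invariants. It is at most $\irr(C)$. We know of no previous general bound in the other direction.

\begin{cor}\label{c-stable}
The degree of irrationality of a variety is bounded in terms of its dimension and its stable degree of irrationality.
\end{cor}

We outline the proof of Theorem \ref{t-main}. It reduces to the case of a cover $D\bir Y$ with no intermediate fields, where $Y$ is rationally connected and $D$ is uniruled. The main task is to find a fibration of $D$ with birationally bounded fibres. Such a fibration can be enlarged until its fibres are uniruled, and then induction on dimension applies.

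For a Galois cover the fibration comes from the minimal model program on $Y$. In general $K_D$ sees only part of the ramification, so we study the Galois closure $W$. If $W$ is of general type, we count sections on $D\times D$ to show that $K_W$ has bounded Seshadri constant (Section \ref{s-gt}). Otherwise we show that the Iitaka fibration of $W$ is isotrivial, with fibres dominated by an abelian variety. We then use a flat structure on its base to handle fibres of large multiplicity (Section \ref{s-cy}).

The proof uses the recently established existence of good minimal models \cite{OAI}, and the bounds are not effective. We do not prove the weak form of the question for $\dim Z\ge4$, nor do we address the variant with covering gonality suggested in \cite{BL}.

\section{Examples}

\begin{exam}
Theorem \ref{t-lcy} needs the full strength of Theorem \ref{t-main}. Suppose $\dim D=n$ and $\irr(D)=k$. Then $D$ is birational to a hypersurface
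\[
D'=\{y^k+f_1(x)y^{k-1}+\dots+f_k(x)=0\}\subset X=\PP(1^{n+1},a)
\]
for some $a$. This hypersurface avoids the vertex and has multiplicity $\le k$ everywhere. So $(X,\frac1kD')$ is lc, and $-(K_X+\frac1kD')$ is ample. Thus every variety with $\irr\le k$ occurs in Theorem \ref{t-lcy}, with $t=1/k$.
\end{exam}

\begin{exam}
The given cover need not be bounded even when $D$ is fixed. Let $S\subset\PP^3$ be a smooth quartic and let $D=S\times\PP^1$. Projecting $S$ from a point that moves along a rational curve gives a map of degree $4$ from $D$ to a rational $3$-fold, and the curve can have any degree. This is why, in Section \ref{s-prep}, we keep only the fibration and forget the cover.
\end{exam}

\section{Preliminaries}

\subsection{Conventions}
From now on we work over an arbitrary field $\KK$ of characteristic $0$. Varieties are projective and geometrically integral, and we pass to higher smooth models without comment. A \emph{fibration} is a dominant rational map with geometrically integral generic fibre. The invariant $\irr$ is computed with maps defined over the ground field, so it is submultiplicative in fibrations. The \emph{birational degree} of a variety is the least degree of an embedded birational model over the ground field. It is at least $\irr$.

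In Sections 3--6, \emph{bounded} means bounded in terms of $n=\dim D$ and $k$, and $c$ denotes various bounded positive constants. We write $a\lesssim b$ for $a\le cb$. For divisors, $A\lesssim A'$ means that $cA'-A$ is pseudo-effective.

A \emph{bounded fibration} of $D$ is a fibration $D\bir Z$ such that $\dim Z<n$, $\irr(Z)$ is bounded, and the generic fibre has bounded birational degree.

Geometric arguments take place over $\overline\KK$, which we may identify with $\CC$. Objects canonically attached to data over $\KK$ are Galois invariant.

For a rational $m$-canonical form $\eta$ and a divisorial valuation $w$ with value group $\Z$, put $a_\eta(w)=1+\frac1m\operatorname{ord}_w\eta$, and extend this homogeneously in $w$. This function is unchanged by finite covers. The form $\eta$ is regular if and only if $a_\eta(w)\ge1$ for all such $w$.

\subsection{Minimal models}
Our terminology for pairs is that of \cite{BL}. A projective lc pair with rational boundary and pseudo-effective log canonical divisor has a good minimal model \cite[Theorem 11.1]{OAI}; see also \cite{LA}. So this divisor is the sum of a semi-ample \emph{positive part} and a fixed \emph{negative part} on a suitable model. In particular a non-uniruled variety has $\kappa\ge0$.

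We use the boundedness of $\epsilon$-lc Fano varieties \cite{B21} in the following form: a bounded multiple of $-K$ is very ample of bounded degree.

\subsection{Positivity}
We use the following three results.
\begin{enumerate}
\item[(P1)] If $A,A'$ are nef and $A$ is big, then $n\frac{A'\cdot A^{n-1}}{A^n}A-A'$ is pseudo-effective (Siu's inequality).
\item[(P2)] Let $(V,\Theta)$ be log smooth with $K_V+\Theta$ pseudo-effective. Then $K_V+\Theta-c_1(\mathscr S)$ is pseudo-effective for every subsheaf $\mathscr S$ of the orbifold cotangent sheaf $\Omega(V,\Theta)$ \cite[Theorem 1.3]{CP}.
\item[(P3)] If $(V,\Theta)$ is lc and $K_V+\Theta$ is nef and big, then $\Omega(V,\Theta)$ is semistable with respect to $K_V+\Theta$ \cite[Theorem C]{GT}.
\end{enumerate}
Here $\Omega(V,\Theta)$ lives on an adapted cover. Along a component $\{t=0\}$ of coefficient $1-\iota$ it is generated by $t^\iota\dlog t$ and the differentials of the other coordinates.

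\subsection{Bounded families}

\begin{lem}\label{l-rc}
A rationally connected variety of dimension $\le n$ has bounded $\irr$.
\end{lem}
\begin{proof}
It is birational to a terminal Mori fibre space. The generic fibre has bounded birational degree and the base is rationally connected. Apply induction on dimension.
\end{proof}

\begin{lem}\label{l-family}
Let $F$ have bounded birational degree and dimension $\le n$.
\begin{enumerate}
\item Its MRC quotient has bounded birational degree.
\item If $F$ is not uniruled, then the base and the generic fibre of its Iitaka fibration have bounded birational degree.
\item If $\kappa(F)=0$, then $F$ has a model $F_0$ with canonical singularities, $mK_{F_0}\sim0$ for a bounded $m$, and a very ample divisor of bounded degree.
\end{enumerate}
\end{lem}
\begin{proof}
The variety $F$ is birational to a hypersurface of bounded degree. Such hypersurfaces are parametrised by a scheme of finite type over $\Q$. Perform the constructions over its generic points, spread them out, and use Noetherian induction. This is legitimate because rational connectedness, uniruledness and plurigenera are invariant in smooth families.
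\end{proof}

The next lemma is a variant of results in \cite{EKL,HK}.

\begin{lem}\label{l-sesh}
Let $P$ be nef and big on a variety $V$ of dimension $\le n$, and let $s\ge1$. Call a curve $\ell$ through a very general point $x$ \emph{short} if $P\cdot\ell\le s\operatorname{mult}_x\ell$. There is a fibration $V\bir Z$, canonically attached to $(P,s)$, which contracts all short curves and whose general fibre $F$ has $\vol(P|_F)\le(ns)^n$.
\end{lem}
\begin{proof}
Starting from $x$, move along a short curve to a very general point of it, and repeat. Let $F_x$ be an irreducible variety of maximal dimension swept out in this way. It is reached in at most $n$ steps. By maximality, every chain starting at a very general $y\in F_x$ stays in $F_x$, so $F_y=F_x$. Hence the $F_x$ are the fibres of a fibration.

Suppose that a member of $|P|_F|_\Q$ has multiplicity $\mu>s$ at $x$. Every member with multiplicity $>s$ at $x$ contains the short curves through $x$. So by the differentiation lemma \cite[Proposition 2.3]{EKL}, our member has multiplicity $\ge\mu-s$ along them. Repeating this $n$ times shows $\mu\le ns$, which bounds the volume.
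\end{proof}

\subsection{Primitive covers}\label{ss-prim}
Let $\pi\colon D\to Y$ be generically finite of degree $\le k$. Let $W$ be its Galois closure over $\KK(Y)$, with group $G$, and let $\pi_a\colon W\to D$ be the projections. We call the indices $a$ the \emph{sheets}. The geometric components of $W$ are conjugate, and geometric statements refer to any one of them. We choose $Y$ smooth so that the reduced branch divisor $\Delta$ has simple normal crossings.

We call $\pi$ \emph{primitive} if it has degree $>1$ and there are no intermediate fields. Then every normal subgroup of $G$ is trivial or transitive on the sheets. In particular:
\begin{enumerate}
\item[(N)] a canonically defined subgroup of the geometric Galois group of $Y$ acts either trivially or transitively on the sheets.
\end{enumerate}

\begin{lem}\label{l-threshold}
Suppose $Y$ is rationally connected and $K_Y+\epsilon\Delta$ is not pseudo-effective, where $\epsilon\in(0,\frac12]$ depends only on $n,k$. Then $D$ has a bounded fibration.
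\end{lem}
\begin{proof}
The MMP for $K_Y+\epsilon\Delta$ ends with a Mori fibre space over a rationally connected base $Z$. Its generic fibre has a very ample divisor $H$ of bounded degree, for which $\Delta$ has bounded degree.

Let $D\bir Z'$ be the Stein factorisation of $D\bir Z$, and let $F$ be a smooth model of its generic fibre. Then $\irr(Z')$ is bounded by Lemma \ref{l-rc}. The system $|K_F+(n+2)H|$ is birational and has bounded $H$-degree. By the Hodge index inequality its moving part has bounded volume.
\end{proof}

\section{Galois closures of general type}\label{s-gt}

The next result compares multiplicities along the diagonal of $D\times D$ with multiplicities along the other components of $D\times_YD$. The use of the diagonal goes back to \cite{EKL}, and for gonality to \cite{HT}.

\begin{prop}\label{p-gt}
Let $\pi\colon D\to Y$ be primitive. Assume $W$ is of general type, and let $L$ be the positive part of $K_W$. If $D$ is not of general type, then the Seshadri constant of $L$ at a very general point is bounded.
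\end{prop}

\begin{proof}
The class $L$ descends to a semi-ample class on $Y$, whose Seshadri constant is smaller by a factor of at most $k!$. Suppose that $S=\delta L$ has Seshadri constant $>1$ on $Y$, where $\delta\in\Q^{>0}$. We show that $K_D$ is big if $\delta$ is small. All constants below are independent of $\delta$.

\emph{Step 1: Wronskians.}
The bundle of $j$-jets of $mS$ has rank $\rho=\binom{n+j}{n}$ and determinant $\rho(mS+\frac{j}{n+1}K)$. For $j=m\gg0$ it is generically generated by sections of $mS$. Hence $K_Y+(n+1)S$ is $\Q$-effective.

Let $A_Y$ and $A$ be the positive parts of $K_Y+(n+2)S$ and $K_D+(n+2)S$. Then $A_Y-S$ and $A-\pi^*A_Y$ are $\Q$-effective. Put $A_a=\pi_a^*A$. For $a\ne b$, let $R_{ab}$ be the reduced divisor on $W$ along which $\pi_a=\pi_b$. We claim that
\begin{equation}\label{e-R}
R_{ab}\lesssim A_a+A_b.
\end{equation}

Take $j=(n+1)l$ and $m=(n+2)l$ with $l\gg0$. Sections of $m\pi^*S$ separate $j$-jets at two points of a very general fibre of $\pi$. So the determinant of the jets of suitable $2\rho$ sections is a section $\Phi$ of $\rho l(A\boxtimes A)$ on $D\times D$ which does not vanish identically on $(\pi_a,\pi_b)(W)$. Here we have divided by the fixed part on each factor.

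The order of $\Phi$ along the diagonal is at least the sum of the degrees of the $2\rho$ lowest monomials minus twice that of the $\rho$ lowest. This is asymptotic to $(2^{1/n}-1)\frac{2n}{n+1}\rho j$. Pulling $\Phi$ back to $W$ gives \eqref{e-R}.

\emph{Step 2: an upper bound for sections.}
Let $m\gg0$ be divisible, let $\mu\le cm$, and let $\mathscr G\subset\Sym^\mu\Omega_D\otimes\OO(2mA)$ be a subsheaf. We claim that
\begin{equation}\label{e-h0}
h^0(\mathscr G)\lesssim\operatorname{rank}(\mathscr G)\,m^nA^n.
\end{equation}
By (P2), the maximal slope of $\Omega_D$ with respect to $A^{n-1}$ is at most $(K_D+(n+2)S)\cdot A^{n-1}=A^n$. Fix $l\gg0$ and a very general flag cut out by members of $|lA|$, ending in a curve $\ell$. By the Mehta--Ramanathan theorem, $\mathscr G|_\ell$ has maximal slope $\lesssim mA\cdot\ell$.

Filter $H^0(\mathscr G)$ by the orders of vanishing along the flag. At most $c(m/l)^{n-1}$ graded pieces are non-zero, and each has dimension $\lesssim\operatorname{rank}(\mathscr G)\,ml^{n-1}A^n$. This proves \eqref{e-h0}.

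Consequently, vanishing to order $cm$ along the diagonal imposes $\lesssim m^{2n}A^n$ conditions on sections of $2m(A\boxtimes A)$.

\emph{Step 3: a lower bound.}
Fix $a\ne b$ and let $T=(\pi_a,\pi_b)(W)\subset D\times D$. We claim that vanishing to order $>m$ along $T$ imposes $\gtrsim m^{2n}(A_a+A_b)^n$ conditions on sections of $2m(A\boxtimes A)$.

Filter $H^0(D\times Y,m(A\boxtimes S))$ by the order $\mu$ along the graph of $\pi$. Since sections of $mS$ generate $m$-jets generically, the graded pieces with $\mu\le m$ have total dimension at least
\[
\tbinom{n+m}{n}h^0(mA)\gtrsim m^{2n}A^n.
\]
The $\mu$-th piece consists of sections of $\Sym^\mu\pi^*\Omega_Y\otimes\OO(m(A+S))$, which embeds in $\Sym^\mu\Omega_D\otimes\OO(2mA)$. By \eqref{e-h0}, the ranks of the subsheaves generated by these pieces add up to $\gtrsim m^n$.

Pull back to $D\times D$ and multiply by a section of $m(A-S)$. We obtain $\gtrsim m^n$ sections of $m(A\boxtimes A)$, of order $\le m$ along $T$, whose leading terms are linearly independent over the function field of $T$. As $A$ is semi-ample, there are also $\gtrsim m^n(A_a+A_b)^n$ sections of $m(A\boxtimes A)$ with linearly independent restrictions to $T$. The products of the two collections are independent modulo sections of order $>m$ along $T$. This proves the claim.

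\emph{Step 4: the $A_a$ are comparable.}
Let $\gamma=A_Y^{n-1}$, and choose $a\ne b$ so that $r=R_{ab}\cdot\gamma$ is maximal. The ramification formula gives $A_i\cdot\gamma\lesssim A_Y^n+r$ for all $i$. If $r\le A_Y^n$, then (P1) gives $A_i\lesssim A_Y\lesssim A_1$ for all $i$.

Suppose $r>A_Y^n$. Since $\Omega_D\subset\pi^*\Omega_Y(K_{D/Y})$, (P2) shows that $\pi_b^*\Omega_D$ has maximal $\gamma$-slope $\lesssim r$. Let a section of $2m(A\boxtimes A)$ have order $\nu$ along the diagonal and order $\mu$ along $T$. Pull it back to $W\times D$ by $\pi_a\times\mathrm{id}$. Its leading term along the graph of $\pi_b$ is a non-zero section of
\[
\Sym^\mu\pi_b^*\Omega_D\otimes\OO(2m(A_a+A_b))
\]
which vanishes to order $\ge\nu-\mu$ along $R_{ab}$. Taking degrees gives $\nu\lesssim m+\mu$.

So vanishing to order $cm$ along the diagonal forces vanishing to order $>m$ along $T$. By Steps 2 and 3, $(A_a+A_b)^n\lesssim A^n$, and hence $A_b\lesssim A_a$ by (P1). The same holds for all $G$-translates of $(a,b)$. By primitivity these form a strongly connected graph on the sheets. So again $A_i\lesssim A_1$ for all $i$.

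\emph{Step 5.}
Every ramification divisor of $\pi_1$ which is not exceptional over $D$ lies in some $R_{ab}$. Thus \eqref{e-R} and Step 4 give
\[
L\cdot A_1^{n-1}\le K_W\cdot A_1^{n-1}\lesssim A_1^n.
\]
By (P1), $L\lesssim K_D+(n+2)\delta L$. Therefore $K_D$ is big when $\delta$ is small.
\end{proof}

\begin{cor}\label{c-gt}
If $\pi$ is primitive, $Y$ is rationally connected, $D$ is uniruled and $W$ is of general type, then $D$ has a bounded fibration.
\end{cor}
\begin{proof}
Proposition \ref{p-gt} and Lemma \ref{l-sesh} give a $G$-equivariant fibration of $W$ whose fibres have positive dimension and bounded $L$-volume. It induces a fibration of $D$ whose base has degree $\le k$ over a rationally connected variety.

For a bounded $m$, the system $|mK_W|$ is birational \cite{HMX13}. So the invariant sections of a bounded multiple define a birational map of $D$, under which the fibres have bounded degree.
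\end{proof}

\section{Galois closures with Calabi-Yau fibres}\label{s-cy}

In this section $\pi\colon D\to Y$ is primitive, $Y$ is rationally connected, and $D$ is uniruled with MRC quotient $C$. Write $p_a\colon W\to C$ for the maps induced by the $\pi_a$. We assume:
\begin{enumerate}
\item[(H1)] the product of the maps $p_a$ is generically finite onto its image;
\item[(H2)] there is no fibration $Y\bir Z$ with $\dim Z>0$ such that the general fibres of $D\bir Z$ have uniruled components.
\end{enumerate}
By (H1), $W$ is not uniruled. By (H2), \emph{no non-constant algebraic function on $W$ is locally constant on the fibres of every $p_a$}. Indeed, such functions form a Galois invariant field, which would define a fibration of $Y$.

\begin{prop}\label{p-cy}
There is $\epsilon>0$, depending only on $n,k$, such that if $W$ is not of general type, then $K_Y+\epsilon\Delta$ is not pseudo-effective.
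\end{prop}

For the rest of the section $W$ is not of general type. Its Iitaka fibration induces a fibration $Y\bir V$.

\subsection{The Iitaka fibres}
Step 1 below is a Reid--Tai type argument; compare \cite{KL}.

\begin{lem}\label{l-iso}
Over $\CC$ there are an abelian variety $A$, a variety $U$ of general type, and a finite group $\Gamma$ acting diagonally on $A\times U$ and faithfully on $A$, such that birationally
\[
Y=(A\times U)/\Gamma,\quad D=(A\times U)/\Gamma_D,\quad W=(A\times U)/\Gamma_W,\quad V=U/\Gamma
\]
for subgroups $\Gamma_W\subset\Gamma_D\subset\Gamma$. Moreover, the kernel of the action of $\Gamma$ on a non-zero subrepresentation of $H^0(\Omega_A)$ is not transitive on the sheets.
\end{lem}

\begin{proof}
\emph{Step 1.}
Let $K$ be the algebraic closure of $\CC(V)$. By \cite{HP}, a minimal model of the Iitaka fibre over $K$ has a quasi-\'etale cover $\prod\Psi_j$. Here each $\Psi_j$ is irreducible Calabi-Yau, irreducible symplectic, or an isotypic component of the abelian factor. Let $K_j$ be the algebraic closure of $K(\Psi_j)$. These fields are determined by the holonomy and isotypic decompositions, so the Galois group of $Y$ permutes them.

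We claim that the subgroup of the geometric Galois group preserving every $K_j$ is transitive on the sheets. If not, it acts trivially on $\CC(W)$ by (N). Let $\eta$ be a non-zero invariant $m$-canonical form on $W$. We show that $\eta$ is regular on $Y$, which is absurd.

Let $w$ be a divisorial valuation of $Y$ with value group $\Z$, extended to the algebraic closure. Let $g$ be the standard generator of its inertia group, and let $s$ be the order of the permutation of the $K_j$ induced by $g$. Then $g^s$ fixes $\CC(W)$, so we may assume $s>1$.

Choose a tuple $y$ in $K$ whose initial forms are a transcendence basis of the graded field of $K$. Choose similar tuples $x_j$ for $K_j$ over $K$. Then
\[
\eta=f\cdot\Big(\dlog y\wedge\bigwedge_j\dlog x_j\Big)^m,
\]
where $f$ is a product of elements of the fields $K_j$. Thus $a_\eta(w)=w(f)/m+\beta$, where $\beta\ge0$ is the order of the wedge product in the lattice of logarithmic differentials at $w$.

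Modulo $\dlog y$, the forms $\dlog x_j$ span a saturated sublattice. If $j$ lies in a cycle of length $s'$, this sublattice has a basis fixed by $g^{s'}$. The $s'$ conjugates of a basis vector can be replaced by their Fourier components, which have orders at least $0,\frac1{s'},\dots,\frac{s'-1}{s'}$. So the cycle contributes at least $\frac{s'-1}2\dim\Psi_j$ to $\beta$. Hence $\beta\ge\frac12$, and $\beta\ge1$ unless $g$ merely interchanges two elliptic factors.

Let $w'$ be the tensor product over $K$ of the valuations $w|_{K_j}$. Then $w(f)/m=a_\eta(w')\ge0$, so we are done if $\beta\ge1$. In the remaining case the two elliptic factors are not isogenous over $K$, so $w$ is non-trivial on $K$. The element $g^2$ preserves $w'$ and multiplies initial forms of value $\lambda$ by $e^{4\pi i\lambda}$. So $w'$ takes values in $\frac12\Z$ on $\CC(W)$, and $a_\eta(w')\ge\frac12$. Thus $a_\eta(w)\ge1$ in all cases, and the claim follows.

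By the claim and (H1), \emph{every $p_a$ is non-constant on every factor $\Psi_j$.}

\emph{Step 2.}
Fix $p=p_a$. Let $\Psi_\tau$ be the family of copies of one factor, which sweeps out a cover of $W$, and let $r>0$ be the rank of $p$ on $\Psi_\tau$. Take a non-zero pluricanonical form on $C$. Contracting it with $\dim C-r$ normal fields coming from the parameter space gives a holomorphic tensor on a resolution of $\Psi_\tau$.

Such tensors are parallel on the smooth locus \cite[Theorem A]{GGK}. So a normal field of this kind which vanishes at a general point vanishes identically. It follows that the image $p(\Psi_\tau)$ stays fixed as we move along a fibre of $p$.

This image inherits a pluricanonical form. Its pullback is parallel, so it is a power of a decomposable holomorphic $r$-form $\sigma_\tau$. If $\Psi_\tau$ is not abelian, then $\sigma_\tau$ is its volume form. Otherwise it is the volume form of an abelian quotient.

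Along a fibre of $p$, the form $\sigma_\tau$ is pulled back from a fixed cyclic cover of the image, so its periods are constant. By the local Torelli theorem (see \cite{Ka}), $\Psi_\tau$ has constant moduli along that fibre. In the abelian case we use here that $\Psi_\tau$ is isotypic. This holds for all $a$, so each factor has constant moduli by (H2).

\emph{Step 3.}
Now $\Psi=\Psi_\tau$ is fixed. Along a fibre of $p$, the maps from $\Psi$ to the fixed image vary by a rational vector field on $\Psi$, or on its abelian quotient. The contraction of this field with $\sigma_\tau$ is holomorphic, so the field is holomorphic.

If $\Psi$ is not abelian, the field vanishes. Functions on $\Psi$ are then locally constant on the fibres of all the $p_a$, contrary to (H2). So $\prod\Psi_j$ is a constant abelian variety $A$.

Thus $Y$ has a Galois cover $A\times U$, whose group $\Gamma$ acts on $A$ by affine maps over $U$. The translation parts form a torsion cohomology class. After enlarging $U$ and translating by a section, they become constant.

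\emph{Step 4.}
Let $P_a\subset H^0(\Omega_A)$ be the annihilator of the kernel of $dp_a|_A$. These spaces are conjugate, and they span $H^0(\Omega_A)$ by (H1).

The arguments of Steps 2 and 3 apply to the whole of $A$. They show that along a component $F$ of a general fibre of $p_1$, the maps $p_1|_A$ vary only by translations. So $dp_1\colon\operatorname{Lie}A\to T_{p_1(F)}C$ is constant along $F$. Hence the stabiliser of $F$ in $\Gamma_D$ acts trivially on $P_1$.

Let $\mathfrak A\ne0$ be a subrepresentation, and let $\alpha\ne0$ lie in the equivariant projection of $P_1$ to $\mathfrak A$. Then $\alpha|_F$ descends to a holomorphic form on a fibre of $D\bir C$. That fibre is rationally connected, so $\alpha|_F=0$.

If the kernel of the action on $\mathfrak A$ were transitive, $\alpha$ would vanish on the fibres of all the $p_a$. Their images in $A$ would then lie in translates of one proper abelian subvariety, contrary to (H2). This proves the last assertion.

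By (N), elements acting trivially on $H^0(\Omega_A)$ therefore lie in $\Gamma_W$. So we may divide by the kernel of the action on $A$. Finally, $U$ is of general type because $\kappa(W)=\dim U$.
\end{proof}

Let $\Lambda\subset\Gamma$ be the subgroup of translations, and let $\Gamma_0$ be the kernel of the action on $U$. We may assume $\Lambda\cap\Gamma_0=1$. The group $\Gamma/\Lambda$ embeds in $\operatorname{GL}(H_1(A,\Z))$, so it has bounded order. The difficulty is that $\Lambda$ may be large.

\subsection{Pluricanonical forms}\label{ss-iota}
If $h\in\Gamma$ acts on $H^0(\Omega_A)$ with eigenvalues $e^{2\pi i\alpha_l}$, where $0\le\alpha_l<1$, put $\age(h)=\sum\alpha_l$.

Let $u$ be a divisorial valuation of $V$ with value group $\Z$, and let $e(u)$ be its ramification index in $U$. Let $g\in\Gamma$ be an inertia element which multiplies a uniformiser by $e^{2\pi i/e(u)}$. Define
\[
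\iota(u)=\max\Big\{\frac{1-\age(h)}j\ \Big|\ j\ge1,\ h\in g^j\Gamma_0\text{ has a fixed point on }A\Big\}.
\]
Define $\iota_D,\iota_W$ in the same way using $\Gamma_D,\Gamma_W$. Extending homogeneously, we have $0<\iota_W\le\iota_D\le\iota$. These functions and $e(u)$ depend only on local monodromy, so they are canonical.

Since ages have bounded denominators, the numbers $1-\iota(u)$ lie in a fixed DCC set. Moreover
\begin{equation}\label{e-iota}
\iota(u)\le c/e(u),\qquad\text{and}\qquad 1-\iota(u)\ge1/c\ \text{ if }e(u)>1.
\end{equation}
The same holds for $\iota_D$ on $V_D=U/\Gamma_D$.

Let $\eta=\zeta\cdot(dz)^m$, where $\zeta$ is a rational $m$-canonical form on $V$ and $dz$ is the volume form of $A$. Suppose that a valuation $w$ of $Y$ restricts to $ju$ and has inertia generator $h$. Then
\begin{equation}\label{e-RT}
a_\eta(w)\ge j\,a_\zeta(u)+\age(h),
\end{equation}
with equality for the monomial valuation along the fixed locus of $h$. This is the Reid--Tai computation, and it includes the case $j=0$.

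Assume that no element of $\Gamma_0\setminus\{1\}$ with a fixed point has age $<1$. Then $\eta$ is regular on $Y$ exactly when $a_\zeta\ge\iota$. On a sufficiently high log smooth model of $V$, such forms $\zeta$ are the sections of multiples of
\[
K_V+\Theta,\qquad\Theta=\sum_E(1-\iota(E))E.
\]
Indeed, once the branch locus has simple normal crossings, only finitely many toroidal valuations impose further conditions, and we extract them. Define $\Theta_D$ on $V_D$ similarly.

\subsection{Proof of Proposition \ref{p-cy}}
Suppose there is a sequence of covers, indexed by $i$, such that $K_Y+\epsilon_i\Delta$ is pseudo-effective and $\epsilon_i\to0$. We usually omit the index.

\emph{Step 1: passing to the base.}
There is a rational pluricanonical form $\eta$ on $Y$ with $a_\eta(w)\ge1-\epsilon_i$ for all $w$, and $a_\eta(w)\ge1$ if $w$ is unramified in $W$. Its pullback to $A\times U$ has no horizontal poles, so $\eta=\zeta\cdot(dz)^m$.

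By \eqref{e-RT}, the assumption on $\Gamma_0$ in \ref{ss-iota} holds for $i\gg0$. Also
\begin{equation}\label{e-almost}
a_\zeta(u)\ge\iota(u)-c\epsilon_i\ \text{ for all }u,\qquad a_\zeta(u)\ge1\ \text{ if }e(u)=1.
\end{equation}
Since $D$ is uniruled, $K_{V_D}+\Theta_D$ is not pseudo-effective.

\emph{Step 2: the base is bounded.}
Let $P$ be the positive part of $K_U$. On a high model of $V$ it is the positive part of $K_V+\sum(1-1/e(E))E$.

Fix a small $\delta>0$ depending on $n$, and obtain $\Theta^-$ from $\Theta_D$ by lowering all coefficients $>1-\delta$ to $1-\delta$. The MMP for $K_{V_D}+\Theta^-$ ends with a Mori fibre space whose general fibre $F$ is bounded. By \eqref{e-iota}, $P\le K_{V_D}+c\Theta^-$. So general points of $F$ are joined by curves of bounded $P$-degree.

We claim that $K+\Theta_D$ is not pseudo-effective on a smooth model of $F$. Otherwise, take the pseudo-effective threshold on the segment from $\Theta^-$ to $\Theta_D$. The MMP produces a log Calabi-Yau pair with a coefficient in $[1-\delta,1)$, whose coefficients outside this interval lie in a fixed DCC set. For small $\delta$ this contradicts the global ACC \cite[Theorem 1.5]{HMX14}. So the preimage of $F$ in $D$ is uniruled.

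The fibration of $V$ given by Lemma \ref{l-sesh}, for $P$ and a suitable bounded $s$, contracts the images of these fibres $F$. By (H2) its base is a point. Hence $\vol(P)$ is bounded. By \cite[Theorem 1.3]{HMX14} and \cite[Theorem 3.1]{HMX13}, there is a log smooth model $(V,\Sigma)$ over $\KK$, belonging to a bounded family, such that $U\to V$ is \'etale outside $\Sigma$.

\emph{Step 3: the limiting boundary.}
Put $U_0=U/\Lambda$, a cover of $V$ of bounded degree, and let $U_0^\circ$ be the part over $V\setminus\Sigma$. After passing to a subsequence, the pairs $(V,\Sigma)$ and the covers $U_0,V_D$ lie in one topologically trivial family. We may also assume that the representation of $\Gamma/\Lambda$ on $H_1(A,\Q)$ is fixed.

By a diagonal argument, the image in $\Lambda_i$ of each class in $H_1(U_0^\circ,\Z)$ has order either bounded or tending to infinity. Let $H_b$ be the saturated subgroup of classes of bounded order. Call a valuation $u$ \emph{finite} if its meridian lies in $H_b$, and \emph{infinite} otherwise.

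In each cone of $(V,\Sigma)$ the finite toroidal valuations form a rational subcone. So after fixed toroidal blow-ups there is a reduced divisor $B\le\Sigma$ such that $u$ is infinite exactly when $u(B)>0$. For $i\gg0$ these subcones are spanned by the valuations with $u(\Sigma)$ and $e(u)$ below a fixed constant. They are therefore Galois invariant.

For infinite $u$ we have
\begin{equation}\label{e-inf}
\iota(u)\le\epsilon_i'\,u(B),\qquad\text{where }\epsilon_i'\to0.
\end{equation}
Indeed, $\iota\le1$, and the valuations with $u(B)\le M$ have only finitely many meridians modulo $H_b$. For these, $e(u)\to\infty$ uniformly, and \eqref{e-iota} applies.

\emph{From now on we redefine $\iota,\iota_D,\iota_W$ to be $0$ on infinite valuations}, and we change $\Theta,\Theta_D$ accordingly. As in \ref{ss-iota}, the conditions $a_\zeta\ge\iota$ and $a_\zeta\ge\iota_D$ describe the sections of
\[
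L=K_V+\Theta\qquad\text{and}\qquad L_D=K_{V_D}+\Theta_D.
\]
The models and coefficients can now be chosen independently of $i$. By invariance of log plurigenera \cite[Theorem 4.2]{HMX18}, the log Kodaira dimension of any fixed boundary supported over $\Sigma$ is independent of $i$. We obtain the following.
\begin{enumerate}
\item[(a)] $L$ is pseudo-effective, by \eqref{e-almost}. Hence so is $L_D$.
\item[(b)] $L_D-\epsilon B$ is not pseudo-effective for any $\epsilon>0$. Otherwise \eqref{e-inf} would give a pluricanonical form on $D$ for $i\gg0$. In particular $B\ne0$ and $L_D$ is not big.
\item[(c)] $\kappa(L)=0$. Indeed, suppose that the Iitaka fibration $V\bir Z$ of $L$ has $\dim Z>0$. By (H2) the fibres of $D\bir Z$ carry pluricanonical forms. So some $L_D-\epsilon B$ is $\Q$-effective on the generic fibre. As $L_D$ dominates the pullback of an ample class on $Z$, this contradicts (b).
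\end{enumerate}
Fix one member with $i\gg0$. Write $L\sim_\Q N\ge0$, where $N$ is the negative part.

\emph{Step 4: logarithmic forms.}
The map $H_1(U_0^\circ,\Z)\to\Lambda\subset A$ is equivariant. So an element of $\Z[\Gamma/\Lambda]$ which kills $H_1(A,\Z)$ also kills $H_1(U_0^\circ,\Z)/H_b$. Hence every rational constituent of this quotient occurs in $H_1(A,\Q)$.

The cohomology classes vanishing on $H_b$ have residues only over $B$, and some of these residues are non-zero. By Hodge theory they are the residues of logarithmic forms. Let $\EE$ be the sum of all irreducible subrepresentations of $H^0(U_0,\Omega(\log B))$ that are dual to a constituent of $H^0(\Omega_A)$; here we use a log smooth model of $U_0$. The residues form a rational representation, so $\EE\ne0$.

The space $\EE$ is canonical. By Lemma \ref{l-iso} and (N),
\begin{equation}\label{e-faithful}
\text{an element of $\Gamma$ acting trivially on $\EE$ lies in $\Gamma_W$.}
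\end{equation}

Let $\{t=0\}$ be a finite divisor over $V$, with inertia element $g$. The forms in $\EE$ are closed. Locally an eigenform of $g$ is $d\varphi$, where $\varphi$ is holomorphic on $V$ if the eigenvalue is $1$. Otherwise $\varphi=t^\beta\psi$ with $\beta>0$ and $\psi$ a unit at a general point of the divisor.

Suppose that $h\in g^j\Gamma_0$ attains $\iota$. The duality in the definition of $\EE$ gives $j\beta\equiv-\alpha_l\pmod1$ for some exponent $\alpha_l$ of $h$. Thus
\begin{equation}\label{e-beta}
j\beta\ge1-\alpha_l\ge1-\age(h)=j\iota.
\end{equation}
Therefore $\EE$ consists of sections of $\Omega(V,\Theta)$, and also of $\Omega(V_D,\Theta_D)$.

\emph{Step 5: the forms give flat coordinates.}
Let $\mathscr S\subset\Omega(V,\Theta)$ be the saturation of the subsheaf generated by $\EE$. The Pl\"ucker coordinates of $\EE\otimes\OO\to\mathscr S$ are sections of $\det\mathscr S$. By (P2) and (c), they are all proportional and their divisor is $\le N$. So the kernel of $\EE\otimes\OO\to\mathscr S$ is constant, and hence zero.

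Let $\Theta_W=\sum(1-\iota_W(E))E$ on $V$. Then $K_V+\Theta_W$ is big. By \eqref{e-faithful}, along each component of $\Theta_W-\Theta$ some form of $\EE$ is $d(t^\beta\psi)$. So raising the coefficient of this component raises $c_1(\mathscr S)$ by the same amount.

For small rational $s>0$, the divisor $L+s(\Theta_W-\Theta)$ is big, and its minimal model contracts $N$. On that model $c_1(\mathscr S)$ equals the log canonical divisor. By (P3), $\operatorname{rank}\mathscr S=\dim V$.

Thus a basis of $\EE$ gives generically a system of local coordinates on $U_0$. We use it to identify the tangent spaces with $\EE^*$. Let $\omega$ be the wedge product of the basis. A power of $\omega$ is the section defining $N$, and $a_\omega\ge\iota$.

\emph{Step 6: mirrors.}
Call a divisorial valuation $u$ of $U$ a \emph{mirror} if
\[
a_\omega(u)=\iota(u)>\iota_W(u).
\]
Normalise $u$ on $V$. By \eqref{e-faithful}, its inertia element $g$ acts non-trivially on $\EE$. By \eqref{e-beta}, each non-trivial eigenvalue contributes at least $\iota$ to $a_\omega(u)$. So there is exactly one, and near a general point of the divisor the flat coordinates have the form
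\begin{equation}\label{e-flat}
(t^{\iota},y_2,\dots,y_{\dim V}).
\end{equation}
Thus $g$ acts on $\EE^*$ as a complex reflection, with a root line and a fixed hyperplane.

We claim that the element $h$ attaining $\iota(u)$ is unique modulo $\Gamma_0$. Such an $h$ is not in $\Gamma_W$, and equality holds in \eqref{e-beta}. So $h$ has exactly one non-trivial eigenvalue on $A$. Its order $o$ is therefore $2,3,4$ or $6$, and it acts trivially on the quotient of $A$ by an elliptic curve determined by $g$.

Its age cannot be $1-1/o$, since then $h^o=1$ would attain $\iota$ too. Hence $\age(h)\le\frac13$ and $j\iota\in[\frac23,\frac56]$. If $h,h'$ attained $\iota$ with $j<j'$, then $h'h^{-1}$ would have a fixed point and would attain $\iota$ with age $\ge\frac56$. This proves the claim.

Write $h_u$ for this element. Then $h_u\notin\Gamma_W$, and $\iota_D(u)=\iota(u)$ if and only if $h_u\in\Gamma_D$.

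\emph{Step 7: mirrors are not contracted.}
Realise a mirror as a divisor $E$ on a model of $V_D$, and run an MMP for $L_D$. Suppose that $E$ is contracted at some step. Raise its coefficient to $1$ on that model and apply adjunction. The resulting divisor $K_{E^\nu}+\operatorname{Diff}$ is negative on a covering family of curves. We contradict this by constructing a section.

Take the wedge product of $\dim V-1$ general elements of $\EE$. By \eqref{e-flat}, it restricts non-trivially to each divisor over $E$. Its norm therefore restricts to a non-zero $m$-canonical form on $E$ with at most logarithmic poles. It remains to bound these poles where $\operatorname{Diff}$ has coefficient $<1$.

At such a point of codimension two the pair is plt. So it has a smooth quasi-\'etale cover on which $E$ is smooth. On this cover, by \eqref{e-beta}, the norm has poles of order at most $m$ times the coefficient along the other boundary components. Hence its restriction to $E$ has poles bounded by $m\operatorname{Diff}$, as required.

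\emph{Step 8: conclusion.}
Let $q\colon V_D\bir T$ be the Iitaka fibration of $L_D$. Its fibres have positive dimension by (b). On a good minimal model the divisor $\sum(a_\omega(E)-\iota_D(E))E\sim_\Q L_D$ is vertical. By Step 7, every mirror which is horizontal over $T$ therefore has $\iota_D=\iota$, that is, $h_u\in\Gamma_D$.

A horizontal mirror exists. Indeed, the log canonical divisor defined by $\iota_W$ is big. So some horizontal divisor on the minimal model has $\iota_W<\iota_D$, and for it $a_\omega=\iota_D\le\iota\le a_\omega$.

Let $\mathfrak R\subset\EE^*$ be the span of the root lines of the horizontal mirrors. It is $\Gamma_D$-invariant. We show that it is tangent to the fibres of $q$.

The first argument of Step 5 applies to a general fibre, which has log Kodaira dimension $0$. It shows that along each component of the preimage of this fibre in $U_0$, the tangent space is a constant subspace of $\EE^*$. A horizontal mirror meets that component. By \eqref{e-flat}, the subspace is invariant under the corresponding reflection and is not contained in its fixed hyperplane. So it contains the root line.

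If a mirror is vertical, then $\mathfrak R$ lies in its fixed hyperplane. Otherwise, by \eqref{e-flat}, the integral curves of a constant vector field from $\mathfrak R$ would cross the mirror and sweep out an open set, and the mirror would be horizontal.

So every $h_u$ preserves $\mathfrak R$. The set of mirrors is canonical, so the $h_u$ generate a transitive subgroup by (N). Together with $\Gamma_D$ they generate $\Gamma$. Hence $\mathfrak R$ is $\Gamma$-invariant.

It follows that every conjugate of a horizontal mirror $u$ has its root line in $\mathfrak R$, and so is horizontal. Then all conjugates of $h_u$ lie in $\Gamma_D$. This means $h_u\in\Gamma_W$, a contradiction. \qed

\section{Enlarging bounded fibrations}\label{s-prep}

We first record two consequences of the positivity of direct images.

\begin{lem}\label{l-PS}
Let $f\colon D\to Z$ be a contraction from a smooth variety, with general fibre $F$. Let $H$ be very ample of bounded degree on $Z$, and let $\ell$ be a general curve section. Let $P$ be a divisor on $D$, and let $m$ be a bounded integer such that $(F,\frac1mM)$ is klt for all $M\in|P|_F|_\Q$.
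\begin{enumerate}
\item If $P$ is $\Q$-effective, then $f_*\OO(mK_D+P+cH)$ is generically globally generated.
\item If $f_*\OO(mK_D+P)$ is non-zero and its slope on $\ell$ is bounded above, then $\vol(P+cH)\lesssim\vol(P|_F)$.
\end{enumerate}
\end{lem}
\begin{proof}
By \cite{PS}, if $(D,\Theta)$ is lc and $P'\sim_\Q m(K_D+\Theta)$ is Cartier, then $f_*\OO(P'+m(\dim Z+1)H)$ is globally generated. Now take $M\in|P|_\Q$. On a log resolution, replace the crepant transform of $\frac1mM$ by its fractional part. This changes the direct image to a subsheaf of full rank, so (1) follows.

Let $\mu$ be the supremum of $\deg\mathfrak d$ over $\Q$-divisors $\mathfrak d$ on $\ell$ such that $P-f^*\mathfrak d$ is $\Q$-effective on $f^{-1}\ell$. Applying (1) over $\ell$ shows that the slope in (2) is at least $\mu-c$. So $\mu$ is bounded above. Filtering sections by their orders along a general flag of linear sections of $Z$ gives $h^0(l(P+cH))\le(cl)^{\dim Z}h^0(F,lP)$, which proves (2).
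\end{proof}

\begin{lem}\label{l-Vie}
Let $f\colon D\to Z$ be a contraction of smooth varieties whose general fibre $F$ has $\kappa(F)\ge0$. Let $\mathscr V=f_*\OO(P)$ have rank $\rho>0$. Let $\alpha\in\Q^{>0}$ be such that $(F^\rho,\alpha M)$ is klt for all $M\in|(P|_F)^{\boxtimes\rho}|$. Then for every big $\Q$-divisor $H$ on $Z$ there is a divisor $E$, with image of codimension $\ge2$ in $Z$, such that
\[
K_{D/Z}+\alpha\big(P-\tfrac1\rho f^*c_1(\mathscr V)\big)+f^*H+E
\]
is $\Q$-effective.
\end{lem}
\begin{proof}
This is Viehweg's fibre product argument \cite{V}. Work over the open set where $f$ is flat and $\mathscr V$ is locally free. The inclusion $\det\mathscr V\subset\mathscr V^{\otimes\rho}$ gives an effective divisor $M\sim\sum P_j-c_1(\mathscr V)$ on the $\rho$-fold fibre product.

On a resolution, direct images of multiples of the relative canonical divisor plus $\alpha M$ have weakly positive subsheaves of full rank \cite[Theorem 4.13]{C}. So after adding $\rho H$, a multiple has a section which does not vanish on the diagonal of a general fibre. The fibre product is Gorenstein, so this section pushes down to a section of a multiple of
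\[
\sum_j(K_{D/Z}+\alpha P)_j-\alpha c_1(\mathscr V)+\rho H.
\]
Restrict it to the diagonal.
\end{proof}

\begin{prop}\label{p-grow}
Assume Theorem \ref{t-main} for all $D$ of dimension $<n$. If a uniruled variety $D$ of dimension $n$ has a bounded fibration, then it has one with uniruled general fibres.
\end{prop}

\begin{proof}
Let $f\colon D\to Z$ be a bounded fibration whose fibre $F$ is not uniruled. We choose models so that $F$ lies in a bounded family.

If $F$ is of general type, Steps 1 and 2 produce a bounded fibration over a base of smaller dimension, and we repeat. Otherwise Lemma \ref{l-family} lets us replace $Z$ by the base of the relative Iitaka fibration. Then $\kappa(F)=0$, and Steps 3 and 4 finish the proof.

\emph{Step 1.}
Suppose $F$ is of general type. Fix a bounded, sufficiently divisible $m$, and put $\lambda=c_1(f_*\omega_{D/Z}^m)$. The canonical models of the fibres lie in finitely many stable families over projective bases. On these bases the $m$-th pluricanonical direct images are nef and commute with base change \cite{F,Ko}.

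After blowing up $Z$, there is a finite Galois cover $Z'\to Z$, branched along a simple normal crossing divisor $\Sigma$, over which $D$ is birational to a pullback of one of these families. Compare direct images in codimension one and take norms. This gives
\[
\lambda\sim_\Q M+B,\qquad M\text{ nef},\quad0\le B\le c\Sigma.
\]

By flattening, we may assume that all divisors of $D$ with image of codimension $\ge2$ in $Z$ are exceptional over another smooth model of $D$. Apply Lemma \ref{l-Vie} with $P=mK_{D/Z}$. As $D$ is uniruled, it shows that $K_Z+\epsilon\lambda$ is not pseudo-effective for a fixed small $\epsilon>0$.

\emph{Step 2.}
The generalised pair $(Z,\epsilon B+\epsilon M)$ is $\frac12$-lc, so its MMP ends with a Mori fibre space over some $Z_1$. By the induction hypothesis, $\irr(Z_1)$ is bounded.

Work over the function field of $Z_1$. The new base is a bounded Fano variety with a very ample divisor $H$, and $\lambda$ has bounded degree on a general curve section. Lemma \ref{l-PS}(1) with $P=0$ shows that $|mK_D+cH|$ is birational. Lemma \ref{l-PS}(2), with $P=K_D$ and $m-1$ in place of $m$, bounds its volume. So $D\bir Z_1$ is a bounded fibration.

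\emph{Step 3.}
Suppose $\kappa(F)=0$. Take a relative good minimal model and replace $Z$ by its relative ample model. By Lemma \ref{l-family}(3), the general fibre has a big integral divisor of bounded volume. By \cite[Theorem 1.8]{B23}, the generalised pair $(Z,B_Z+M_Z)$ given by the canonical bundle formula is then $\delta$-lc for a fixed $\delta>0$. In particular, fibres over codimension one points have multiplicities $\le1/\delta$.

As $D$ is uniruled, an MMP for this pair ends with a Mori fibre space over some $Z_1$. Again $\irr(Z_1)$ is bounded. Work over the function field of $Z_1$. Now $Z$ is a bounded $\Q$-factorial Fano variety of Picard number one, with a very ample multiple $H$ of $-K_Z$.

On a smooth model of $D$, outside a subset of codimension two in $Z$, we have
\[
mK_D\sim f^*Q+N.
\]
Here $m$ is bounded, $Q$ is an integral anti-ample divisor, and $N\ge0$ is exceptional over the relative minimal model. In particular the general fibres of $D\bir Z_1$ are uniruled. It remains to bound their birational degree.

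\emph{Step 4.}
Let $A$ be a divisor on $D$ extending the pullback of the very ample divisor of Lemma \ref{l-family}(3). Since $N$ contains no full fibre, the sheaves $f_*\OO(A+jN)$ stabilise in codimension one as $j$ grows. Adding a multiple of the vertical part of $N$ to $A$, we may assume that they all equal $\mathscr V=f_*\OO(A)$. Twisting by $H$, we may also assume $c_1(\mathscr V)/\operatorname{rank}\mathscr V\equiv sH$ with $0\le s<1$.

By Lemma \ref{l-Vie}, $A+m_1K_D+cH+E$ is $\Q$-effective for a bounded multiple $m_1$ of $m$ and some $E$ lying over codimension two. By Lemma \ref{l-PS}(1), the divisor
\[
P=A+m_2K_D+cH+E
\]
defines a birational map for a bounded multiple $m_2$ of $m$.

For any bounded multiple $m_3$ of $m$, the sheaf $f_*\OO(m_3K_D+P)$ agrees in codimension one with $\mathscr V(\frac{m_2+m_3}mQ+cH)$. Its slope is bounded above. So $\vol(P)$ is bounded by Lemma \ref{l-PS}(2).
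\end{proof}

\section{Proof of main results}

\begin{proof}[Proof of Theorem \ref{t-main}]
\emph{Step 1.}
By Lemma \ref{l-rc}, we may assume that $C$ is the MRC quotient of $D$. Let $D\to Y$ be the given cover and $W$ its Galois closure.

Let $W'$ be the Stein factorisation of the product of the maps $p_a\colon W\to C$. The group $G$ acts on $W'$. The quotient $D'$ of $W'$ by the stabiliser of a sheet lies between $D$ and $C$, and it has degree $\le k$ over the rationally connected variety $W'/G$. Replacing $D$ by $D'$, we may assume that (H1) holds. In particular $n=\dim D\le ke$.

We argue by induction on $n$, and then on $k$, over all fields at once. If $D$ is not uniruled, then $C=D$ and Lemma \ref{l-rc} applies. So assume that $D$ is uniruled and $\dim C>0$.

It suffices to find a rationally connected fibration $D\bir T$ with $\dim T<n$ and $\irr(T)$ bounded. Indeed, $C$ is then the MRC quotient of $T$, and induction applies.

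\emph{Step 2.}
Suppose there is a fibration $D\bir Z$ with $\dim Z>0$ and $\irr(Z)$ bounded, whose generic fibre is uniruled and has degree $\le k$ over a rationally connected variety. By induction, applied to the generic fibre, we can take $T$ to be the relative MRC quotient. We use this observation twice.

First, suppose there is an intermediate cover $D\to D_1\to Y$. By induction on $k$, the MRC quotient $C_1$ of $D_1$ has bounded $\irr$. If $C_1$ is a point, replace $Y$ by $D_1$. Otherwise apply the observation to the Stein factorisation of $D\bir C_1$. So we may assume that the cover is primitive.

Second, suppose (H2) fails for a fibration $Y\bir Z$. Replace $Z$ by the relative MRC quotient of $Y$ over $Z$. It is rationally connected, and the fibres of $D$ over it are still uniruled. Apply the observation to the Stein factorisation of $D\bir Z$. So we may assume (H2).

\emph{Step 3.}
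If $W$ is of general type, then $D$ has a bounded fibration by Corollary \ref{c-gt}. Otherwise it has one by Proposition \ref{p-cy} and Lemma \ref{l-threshold}. By Proposition \ref{p-grow}, we may assume that its fibres are uniruled. By Lemma \ref{l-family}(1), the relative MRC quotient $T$ has bounded $\irr$, as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-stable}]
Apply Theorem \ref{t-main} to $C\times\PP^m\to C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-lcy}]
By Theorem \ref{t-main}, it is enough to bound $\irr(D)$ in terms of $d,t$. We do this by induction on $d$, for any prime divisor $D$ over $X$ which has log discrepancy $\le1-t$ and maps to a point $z\in Z$. The use of toroidal models follows \cite{B23,BQ}.

\emph{Step 1.}
Extract $D$. If $\dim X=\dim Z$, then $d\le3$ and the claim follows from \cite[Theorems 1.3 and 1.5]{BL}. So assume $\dim X>\dim Z$, and take $t$ rational.

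By \cite[Theorems 1.7 and 1.8]{B19}, near $z$ there is a complement $B^+\ge tD$ of bounded index. It defines a rational pluricanonical form $\eta$, with $a_\eta\ge0$ over a neighbourhood of $z$ and $a_\eta(D)\le1-t$. Take a terminal model and run an MMP over $Z$. We obtain a Mori fibre space $X_1\to Z_1$ whose generic fibre, together with the support of $B^+$, lies in a bounded family.

\emph{Step 2.}
Let $K$ be the function field of $Z_1$, and let $R\subset K$ be the valuation ring induced by $D$. By \cite[Theorem 2.1]{AK} and Noetherian induction, there are finitely many projective toroidal morphisms $\mathscr X\to S$ with the following property. The generic fibre of $X_1$ is birational to the fibre of one of them over a $K$-point of the open stratum, and the zeros and poles of $\eta$ on this fibre lie in the boundary.

Choose functions $x_1,\dots,x_r$ from a fixed finite list, such that the $\dlog x_j$ generate the relative logarithmic differentials at the centre of $D$ on $\mathscr X$. The function field of $X$ has bounded degree over $K(x_1,\dots,x_r)$.

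The normalised pullback of $\mathscr X$ to $\operatorname{Spec}R$ is toroidal, and $\eta$ has at most logarithmic poles along its boundary and no other poles. So the log discrepancy of $D$ on this toroidal pair is at most $a_\eta(D)<1$. It is an integer, hence $0$.

Thus $D$ induces a monomial valuation on $K(x_1,\dots,x_r)$. The residue field of this valuation is purely transcendental over that of $R$. Therefore $\irr(D)$ is bounded in terms of the degree of irrationality of the residue field of $R$.

\emph{Step 3.}
If $R=K$, then $Z$ is a point and $Z_1$ is rationally connected, so Lemma \ref{l-rc} applies. Otherwise $R$ defines a prime divisor $E$ over $Z_1$ which maps to $z$. Perturb $B^+$ to a klt boundary and apply the canonical bundle formula \cite{A}. This makes $Z_1\to Z$ a Fano type log Calabi-Yau fibration on which $E$ has log discrepancy $\le1-t/2$. By induction $\irr(E)$ is bounded, and the proof is complete.
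\end{proof}

\end{document}
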